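# Localization and absolutely continuous spectrum for exponentially mixing potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** For one-dimensional Schrödinger operators with exponentially mixing potentials, we prove that positivity of the Lyapunov exponent alone implies Anderson localization. We then determine the spectral type for every Hölder potential over a mixing subshift of finite type with a Gibbs measure. The spectrum is localized outside finitely many purely absolutely continuous intervals, and these intervals are absent if the dynamics has a fixed point. In particular, the doubling map and cat map models are localized for every non-constant Hölder sampling function, at every coupling. Finally, we show that the intervals can occur: there is an exponentially mixing potential of positive entropy with absolutely continuous spectrum.

## 1. Introduction

Let $(V(n))_{n\in\mathbb Z}$ be a stationary ergodic process with $|V(n)|\le v$, and let
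$$(H\psi)(n)=\psi(n+1)+\psi(n-1)+V(n)\psi(n)$$
act on $\ell^2(\mathbb Z)$. Let $H^+$ be its Dirichlet restriction to $\{0,1,\dots\}$. Write $A_n$ for the transfer matrix at energy $E$, which sends $(\psi(0),\psi(-1))$ to $(\psi(n),\psi(n-1))$. Put
$$L_n(E)=\tfrac1n\,\mathbb E\log\|A_n\|,\qquad L(E)=\lim_{n\to\infty} L_n(E),\qquad Z=\{E\in\mathbb R:L(E)=0\}.$$

We call the operator **localized on** a Borel set $X$ if the spectral subspace of $X$ is spanned by eigenvectors, and every eigenvector $\psi$ with eigenvalue $E\in X$ satisfies
$$\lim_{|n|\to\infty}\frac1{2|n|}\log\big(|\psi(n)|^2+|\psi(n-1)|^2\big)=-L(E)<0 .$$

### Previous results

Carmona, Klein and Martinelli [CKM] proved localization for non-constant i.i.d. potentials. Damanik, Sims and Stolz [DSS] extended this to random word models, and Damanik, Gorodetski and Kleptsyn [DGK] to finite block factors of i.i.d. sequences.

The basic models with correlations of infinite range are $V(n)=f(T^n\omega)$, with $T$ hyperbolic and $f$ Hölder.

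* Bourgain and Schlag [BS] proved localization for the doubling and cat maps at small coupling, away from certain energies.
* Damanik and Killip [DK] treated the doubling map at all couplings, but for almost every boundary condition rather than a given one.
* Avila, Damanik and Zhang [ADZ1] proved that $Z$ is discrete for non-constant Hölder $f$ over a subshift of finite type *with a fixed point*. In [ADZ2] they proved localization when, in addition, $f$ is *locally constant or small*. These restrictions supply the uniform large deviation estimates on which their proof rests.
* The preprint [PWP] addresses monotone $f$ at large coupling for the doubling map.

In the opposite direction, Avila [Av] and Volberg and Yuditskii [VY] showed that absolutely continuous spectrum does not force almost periodicity. Avila's example is weakly mixing. I know of no earlier example that is mixing or has positive entropy.

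### New results

Call $V$ **exponentially mixing** if there are $C_0,c_0>0$ such that
$$|\operatorname{Cov}(F(V|_I),G(V|_{I'}))|\le C_0\,e^{C_0\ell-c_0\operatorname{dist}(I,I')}\,\|F\|_{\rm Lip}\|G\|_{\rm Lip}\tag{M}$$
for all intervals $I,I'\subset\mathbb Z$ with at most $\ell$ sites. Here $\|F\|_{\rm Lip}$ is $\sup|F|$ plus the Lipschitz constant of $F$ on $[-v,v]^I$ with the sup norm.

Condition (M) holds for $V(n)=f(T^n\omega)$ whenever $T$ is Lipschitz, $f$ is Hölder, and correlations of Hölder observables decay exponentially. Indeed, $F(f,\dots,f\circ T^{\ell-1})$ has Hölder norm at most $Ce^{C\ell}\|F\|_{\rm Lip}$. For non-invertible $T$, one uses the two-sided extension of the process.

**Theorem 1.** *If $V$ satisfies (M), then almost surely $H$ and $H^+$ are localized on $\{E:L(E)>0\}$.*

No large deviation estimate, continuity of $L$, or regularity of the distribution of $V$ is assumed.

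Now let $(\Omega,T)$ be a topologically mixing subshift of finite type. Let $\mu$ be a Gibbs measure, that is, the equilibrium state of a Hölder function. Let $V_\omega(n)=f(T^n\omega)$, where for some $\theta\in(0,1)$
$$|f(\omega)-f(\omega')|\le C\theta^n\quad\text{if }\omega,\omega'\text{ agree on }[-n,n].\tag{1}$$

**Theorem 2.** *Let $f$ be non-constant, and let $d$ be the least period of a periodic potential among the $V_\omega$, $\omega\in\Omega$. There is a set $\Sigma_0\subset Z$, a union of at most $d-1$ compact intervals, with the following properties.*

1. *The set $Z\setminus\Sigma_0$ is countable. Each of the intervals is a connected component of $\sigma(H_\omega)$ for every $\omega$.*
2. *For $\mu$-almost every $\omega$, both $H_\omega$ and $H^+_\omega$ are purely absolutely continuous on $\Sigma_0$ and localized on $\mathbb R\setminus\Sigma_0$. In particular, there is no singular continuous spectrum.*
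3. *The set $\Sigma_0$ is empty if some $V_\omega$ is constant, for example if $T$ has a fixed point. It is also empty if (1) holds for every $\theta>0$, with $C=C(\theta)$.*

**Corollary.** *Let $T$ be the map $x\mapsto kx \bmod 1$ with $k\ge2$, or a hyperbolic toral automorphism. Let $f$ be any non-constant Hölder function and $\lambda\neq0$. For Lebesgue almost every $x$, the operator with potential $\lambda f(T^nx)$ (on the half-line in the first case) is localized on $\mathbb R$.*

This follows by Markov coding, because the fixed point $0$ gives a constant potential.

**Theorem 3.** *There is a mixing four-state Markov chain with the following property. For every $\theta\in(0,1)$ and every sufficiently small $\varepsilon>0$, there is a non-constant $f$ satisfying (1) for which $\Sigma_0=[-2\varepsilon,2\varepsilon]$. Almost surely, $H_\omega$ has purely absolutely continuous spectrum on this interval and nonempty localized spectrum outside it.*

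The potential in Theorem 3 is exponentially mixing and has positive entropy. The theorem shows that the fixed point hypothesis of [ADZ1] cannot be removed. It also shows that no fixed exponential rate suffices in the last assertion of Theorem 2.

All results concern spectral type and eigenfunction decay. We make no claim about dynamical localization. Auxiliary notation is local to each section.

## 2. Proof of Theorem 1

Let $N$ be the density of states measure, $N(S)=\mathbb E\langle\delta_0,P_S\delta_0\rangle$, where $P_S$ is the spectral projection of $H$. Put $J=[-v-3,v+3]$. In this section **$r$ ranges over powers of two**, and
$$a_r(E)=r\,N\big([E-7e^{-r/2},E+7e^{-r/2}]\big).$$
The Thouless formula $L(E)=\int\log|E-y|\,dN(y)$ and the inequality $L\ge0$ give
$$\sup_{E\in\mathbb R}\sum_r a_r(E)\le 4\sup_{E\in\mathbb R}\int\log^+\frac7{|E-y|}\,dN(y)<\infty .\tag{2}$$

This is a summable form of the Craig–Simon bound [CS]. As in [CKM], we turn regularity of $N$ into an estimate on resonances. We then discard resonant energies scale by scale, in the spirit of [vDK, BK].

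The probabilities obtained from (2) are only summable over geometric scales, which is far too weak for a union bound over the eigenvalues of a box. The new step is to weight each energy by a local substitute for its spectral mass. These weights have bounded sum, so summability is enough.

### 2.1. Counting approximate eigenfunctions

For a finite interval $B\subset\mathbb Z$, let $H_B$ be the Dirichlet restriction of $H$, and let $B^+$ be $B$ together with its two neighbours. For $a<b$ put
$$p_{a,b}(E)=\det\big(E-H_{[a+1,b-1]}\big),\qquad p_{a,a+1}=1 .$$
Let $s_1\le\dots\le s_{|B|}$ be the singular values of $H-E:\ell^2(B)\to\ell^2(B^+)$. They are 1-Lipschitz functions of $E$ and of $V|_B$. Put $M_B(E,\eta)=\#\{j:s_j\le\eta\}$.

**Lemma 4.** *Let $E\in J$.*

* (a) $\prod_j s_j^2=\sum_{a<b\text{ in }B^+}p_{a,b}(E)^2$.
* (b) $M_B(E,3e^{-r})\le C|B|/r$ *for* $r\ge2$.
* (c) $\mathbb E M_B(E,\eta)\le2|B|\,N([E-2\eta,E+2\eta])$.
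* (d) *If $B$ is partitioned into intervals $B_1,\dots,B_t$, then* $M_B\le\sum_iM_{B_i}+4t$.

*Proof.* (a) Deleting rows $a$ and $b$ from the $(|B|+2)\times|B|$ matrix of $H-E$ leaves a minor equal to $\pm p_{a,b}$. Apply the Cauchy–Binet formula.

(b) We have $s_j\le C$, and $\prod s_j\ge1$ by (a).

(c) Let $I=[E-2\eta,E+2\eta]$. A unit vector with $\|(H-E)\phi\|\le\eta$ has $\|P_I\phi\|^2\ge3/4$. Hence $\operatorname{Tr}(1_BP_I)\ge\frac34M_B$. Take expectations.

(d) Let $N_B$ count the eigenvalues of $H_B$ in $[E-\eta,E+\eta]$. By min-max, $M_B\le N_B\le M_B+2$. For the second inequality, restrict to vectors vanishing at both ends of $B$. Removing a bond changes the number of eigenvalues in an interval by at most $2$. ∎

### 2.2. Good intervals

Fix $\gamma>0$, a number $0<\varepsilon\le\min(\gamma,1)/1000$, and a power of two $m\ge2$. Define
$$K=\Big\{E\in[-v-2,v+2]:\ L(E)\ge\gamma,\ \ L_m(E)\le\gamma+\varepsilon,\ \ \sum_{r\ge m}a_r(E)\le\varepsilon\Big\}.$$
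Call an interval $B$ with $\ell$ sites **good at $E$** if
$$\max_{a<b\text{ in }B^+}|p_{a,b}(E)|\ge e^{(\gamma-6\varepsilon)\ell},\qquad |p_{a,b}(E)|\le e^{\gamma(b-a)+6\varepsilon\ell}\quad\text{for all }a<b\text{ in }B^+ .\tag{3}$$
Let $\tau$ be a negative power of two with $32\tau^{1/4}\le\varepsilon$. Constants $C$ may depend on $\gamma,\varepsilon,m,\tau$.

**Lemma 5.** *Let $|B|=\ell$ be a sufficiently large power of two, and let $E_0\in J$. There is a function $F_{B,E_0}$ of $V|_B$, with values in $[0,1]$, such that:*

* *$F_{B,E_0}=1$ whenever $B$ fails to be good at some $E\in K$ with $|E-E_0|\le e^{-\tau\ell}$;*
* *$\|F_{B,E_0}\|_{\rm Lip}\le e^{C_1\ell}$, where $C_1$ depends only on $v$;*
* *$\mathbb E F_{B,E_0}\le Cq_\ell(E_0)$, where*
$$q_\ell(E_0)=\frac1\ell+\sum_{r\le\tau\ell}\Big(\frac r\ell\Big)^{1/4}r\,\nu_r,\qquad \nu_r=N([E_0-6e^{-r},E_0+6e^{-r}]).$$

*Proof.* We show that, outside an event of probability $Cq_\ell(E_0)$, the inequalities (3) hold with $5\varepsilon$ in place of $6\varepsilon$ for all $E\in K$ with $|E-E_0|\le e^{-\tau\ell}$.

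This suffices. Each $p_{a,b}$ is $e^{C'\ell}$-Lipschitz in $V|_B$, with $C'=C'(v)$. Let $\mathcal D\subset[-v,v]^B$ be the set of potentials for which (3) fails at some such $E$, and take $F_{B,E_0}=\max(0,1-e^{C'\ell}\operatorname{dist}(\cdot,\mathcal D))$. For large $\ell$ this function vanishes outside the exceptional event.

*Step 1: local averages.* By (M), a sum of at most $\ell$ consecutive translates of a fixed Lipschitz function of finitely many coordinates has variance $O(\ell)$. We use this twice.

First, $p_{a,b}$ is an entry of a transfer matrix. Cut that matrix into blocks of length $m$ in the $m$ possible ways and average. This gives
$$\log|p_{a,b}(E)|\le\sum_{a<t<b}\tfrac1m\log\|A_{t+m}A_t^{-1}\|+O(m).$$
The summands have mean $L_m(E)$, and are bounded and equicontinuous in $E\in J$. Apply Chebyshev's inequality on a fixed finite net of values of $E$ and of relative positions of $a,b$ in $B^+$. With probability at least $1-C/\ell$, we get $|p_{a,b}(E)|\le e^{\gamma(b-a)+3\varepsilon\ell}$ for all $E\in K$ and all $a,b$.

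Second, let $\varphi_E(y)=\log\max(|y-E|,e^{-m})$. These functions, for $E\in J$, form a compact subset of $C(J)$. They are therefore approximated to any fixed accuracy by finitely many polynomials. For a polynomial $Q$, we have $\operatorname{Tr}Q(H_B)=\sum_{x\in B}\langle\delta_x,Q(H)\delta_x\rangle+O(1)$. So with probability at least $1-C/\ell$, for all $E\in K$,
$$\sum_j\log\max(s_j,e^{-m})\ge\operatorname{Tr}\varphi_E(H_B)\ge\ell\Big(\int\varphi_E\,dN-\varepsilon\Big)\ge(\gamma-\varepsilon)\ell .$$
The first inequality is min-max, and the last is the Thouless formula. Consequently
$$\sum_j\log s_j\ge(\gamma-\varepsilon)\ell-\sum_{r\ge m}r\,M_B(E,e^{-r}).\tag{4}$$

*Step 2: the range $m\le r<\tau\ell$.* Put $h=\lceil r^{3/4}\ell^{1/4}\rceil$, and partition $B$ into consecutive intervals $B_i$ with $h\le|B_i|<2h$. Let $\chi:[0,\infty)\to[0,1]$ be 1-Lipschitz, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Put $Y_i=\sum_j\chi(e^rs_j)$, using the singular values for $B_i$ and $E_0$. Then
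$$M_{B_i}(E,e^{-r})\le Y_i\le M_{B_i}(E_0,3e^{-r}).$$
Lemma 4 gives $\mathbb EY_i\le2|B_i|\nu_r$ and $Y_i\le Ch/r$. Thus $\mathbb EY_i^2\le Ch^2\nu_r/r$.

We also have $\|Y_i\|_{\rm Lip}\le Ce^{2h}$. Bound $\operatorname{Cov}(Y_i,Y_{i'})$ by Cauchy–Schwarz when $|i-i'|$ is below a large constant, and by (M) otherwise. This yields
$$\operatorname{Var}\sum_iY_i\le C\,\frac\ell h\Big(\frac{h^2\nu_r}r+e^{-h}\Big).$$
Hence $\sum_iY_i\le2\ell\nu_r+\ell/h$, except with probability at most
$$C\,\frac h\ell\Big(\frac{h^2\nu_r}r+e^{-h}\Big)\le C\Big(\frac r\ell\Big)^{1/4}r\nu_r+Ce^{-\ell^{1/4}}.$$
These probabilities sum to at most $Cq_\ell(E_0)$. Outside the exceptional events, Lemma 4(d) and $r\nu_r\le a_r(E)$ give
$$\sum_{m\le r<\tau\ell}r\,M_B(E,e^{-r})\le\ell\sum_{m\le r<\tau\ell}\big(2a_r(E)+5(r/\ell)^{1/4}\big)\le3\varepsilon\ell .$$

*Step 3: the range $r\ge\tau\ell$.* By Lemma 4(c), $M_B(E_0,2e^{-\tau\ell})=0$ except with probability $2\ell\nu_{\tau\ell}\le Cq_\ell(E_0)$. In that case all remaining terms in (4) vanish.

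Altogether $\prod_j s_j\ge e^{(\gamma-4\varepsilon)\ell}$. Lemma 4(a) now gives $\max|p_{a,b}|\ge e^{(\gamma-5\varepsilon)\ell}$. ∎

For the rest of this section, $H$ denotes either the whole-line or the half-line operator, and $P_S$ denotes its spectral projections. In the half-line case only nonnegative sites are used. Put $\gamma'=\gamma-70\varepsilon$.

**Lemma 6.** *Let $|B|=\ell$ be large, and let $\operatorname{dist}(x,\mathbb Z\setminus B)\ge\ell/4$.*

* (a) *If $B$ is good at $E$ and $H\psi=E\psi$, then $|\psi(x)|\le e^{-\gamma'|x-y|}|\psi(y)|$ for some $y$ with $|x-y|\ge\ell/5$.*
* (b) *If $B$ is good at every point of a Borel set $S$, then $\|P_S\delta_x\|\le e^{-\gamma\ell/8}$.*

*Proof.* Let $a,b$ attain the maximum in (3). The two inequalities in (3) force $b-a\ge(1-12\varepsilon/\gamma)\ell$. Therefore $x-a\ge\ell/5$ and $b-x\ge\ell/5$, and (3) gives
$$\Big|\frac{p_{x,b}}{p_{a,b}}\Big|\le\tfrac12e^{-\gamma'(x-a)},\qquad\Big|\frac{p_{a,x}}{p_{a,b}}\Big|\le\tfrac12e^{-\gamma'(b-x)}.$$
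The three-term recurrence implies $p_{a,b}\psi(x)=p_{x,b}\psi(a)+p_{a,x}\psi(b)$. This proves (a).

The vectors $\delta_y$ satisfy the same recurrence with $H$ in place of $E$. Hence
$$p_{a,b}(H)\delta_x=p_{x,b}(H)\delta_a+p_{a,x}(H)\delta_b .$$
Split $S$ according to the maximizing pair $(a,b)$. The spectral theorem gives $\|P_S\delta_x\|\le(\ell+2)^2e^{-\gamma'\ell/5}\le e^{-\gamma\ell/8}$. ∎

### 2.3. A local substitute for spectral mass

Let $\rho$ be the spectral measure of $\delta_0$. For $n\ge1$ and $0<\eta\le1$ define
$$w_{n,\eta}(E)=\sup\Big\{\frac{\eta^2|\phi(0)|^2}{\|(H-E-i\eta)\phi\|^2}:\ \phi\ne0,\ \operatorname{supp}\phi\subset[-n,n]\Big\}.$$
This depends only on $V|_{[-n,n]}$. Its Lipschitz norm is at most $3/\eta$, because for a unit vector $\phi$ the norm in the denominator is at least $\eta$ and is 1-Lipschitz in $V$. Dropping the support condition gives
$$w_{n,\eta}(E)\le\eta^2\|(H-E+i\eta)^{-1}\delta_0\|^2=\int\frac{\eta^2}{(y-E)^2+\eta^2}\,d\rho(y).\tag{5}$$

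**Lemma 7.** *Let $S\subset[E-\eta,E+\eta]$ be Borel. Suppose either that $n\ge1/\eta$, or that $\|P_S\delta_x\|\le\eta$ whenever $|x|\in\{n,n+1\}$. Then $\rho(S)\le16\,w_{n,\eta}(E)$.*

*Proof.* Put $g=P_S\delta_0$, so that $g(0)=\|g\|^2=\rho(S)$. We may assume $g\neq0$.

In the first case let $\chi(x)=\max(0,1-|x|/n)$, so that $\|[H,\chi]\|\le2\eta$. In the second case let $\chi=1_{[-n,n]}$, and note that $|g(x)|\le\|P_S\delta_x\|\,\|g\|$. In both cases $\|[H,\chi]g\|\le2\eta\|g\|$. Therefore $\|(H-E-i\eta)\chi g\|\le4\eta\|g\|$. Take $\phi=\chi g$. ∎

### 2.4. The induction

Choose a power of two $D$ with $c_0(D-2)\ge3C_0+C_1+3$. Then choose $\tau$ as above, with also $\tau\le\gamma/(16D)$. For a large power of two $\ell_0$, put
$$\ell_k=(2D)^k\ell_0,\qquad\eta_k=e^{-\tau\ell_k},\qquad n_k=\max\big(D^k\lceil e^{\ell_0}\rceil,\ \ell_k\big),\qquad w_k=w_{n_k,\eta_k}.$$
Then $n_0\ge1/\eta_0$, $n_{k+1}\ge Dn_k$, and $e^{-\gamma\ell_k/8}\le\eta_{k+1}$. Moreover, $n_k=\ell_k$ for all large $k$. Constants below do not depend on $k$ or $\ell_0$.

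Let
$$X_k=\{x:\ n_{k+1}\le|x|\le n_{k+1}+2\ell_{k+2}/\varepsilon\}.$$
Choose a family $\mathcal I_k$ of at most $C$ intervals with $\ell_k$ sites, each meeting $X_k$, such that every $x\in X_k$ is at distance at least $\ell_k/4$ from the complement of one of them. Define random sets of energies by
$$S_0=K,\qquad S_{k+1}=\{E\in S_k:\text{ every }B\in\mathcal I_k\text{ is good at }E\},\qquad S=\bigcap_kS_k.$$
These sets are jointly Borel in $(V,E)$. By Lemma 6,
$$\|P_{S_{k+1}}\delta_x\|\le e^{-\gamma\ell_k/8}\le\eta_{k+1}\qquad(x\in X_k).\tag{6}$$
So Lemma 7 applies to subsets of $S_k$ at every step. For $k=0$ we use its first alternative, and for $k\ge1$ its second. Therefore
$$\rho(S_k\setminus S_{k+1})\le16\sum_{B\in\mathcal I_k}\ \sum_{E_0\in J\cap\eta_k\mathbb Z}w_k(E_0)\,F_{B,E_0}.$$

The two factors depend on intervals with at most $3n_k$ sites, at distance at least $(D-2)n_k$. By (M) and the choice of $D$, their covariance is $O(e^{-2\ell_k})$. There are $O(e^{\ell_k})$ terms. Writing $\bar\rho=\mathbb E\rho$, Lemma 5 and (5) give
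$$\mathbb E\rho(S_k\setminus S_{k+1})\le Ce^{-\ell_k}+C\int\sum_{E_0}\frac{\eta_k^2}{(y-E_0)^2+\eta_k^2}\,q_{\ell_k}(E_0)\,d\bar\rho(y).$$

The kernel has bounded sum over the grid. The points with $|y-E_0|>\sqrt{\eta_k}$ contribute $O(\sqrt{\eta_k})$, since $q_\ell$ is bounded by (2). At the other points, $r\nu_r\le a_r(y)$ for all $r\le\tau\ell_k$. Thus
$$\mathbb E\rho(S_k\setminus S_{k+1})\le\frac C{\ell_k}+C\int\sum_{r\le\ell_k}\Big(\frac r{\ell_k}\Big)^{1/4}a_r(y)\,d\bar\rho(y).$$
Summing over $k$,
$$\mathbb E\rho(K\setminus S)\le\frac C{\ell_0}+C\int\sum_r\min\Big(1,\frac r{\ell_0}\Big)^{1/4}a_r(y)\,d\bar\rho(y).\tag{7}$$
By (2) and dominated convergence, the right side tends to $0$ as $\ell_0\to\infty$.

The sets $X_k$ cover all large $|x|$, so (6) gives $\operatorname{Tr}P_S=\sum_x\|P_S\delta_x\|^2<\infty$. Hence the range of $P_S$ is spanned by finitely many eigenvectors.

Let $\psi$ be an eigenvector with eigenvalue in $S$. For large $|x|$, choose $k$ with $\ell_{k+1}\le\varepsilon|x|<\ell_{k+2}$. Then $X_k$ contains every site within $(1-\varepsilon)|x|$ of $x$. Iterate Lemma 6(a) until the total length of the steps exceeds $(1-\varepsilon)|x|$. We obtain
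$$|\psi(x)|\le e^{-\gamma'(1-\varepsilon)|x|}\|\psi\|_\infty .\tag{8}$$

Let $\ell_0\to\infty$ in (7). Almost surely, $\rho|_K$ is pure point, and the eigenvector of each of its atoms satisfies (8) for large $|x|$. On the half-line, $\delta_0$ is cyclic. On the whole line, stationarity gives the corresponding statement for every $\delta_y$.

Now take the countably many triples $(\gamma,\varepsilon,m)$ with $\gamma,\varepsilon$ rational. By (2), every $E\in[-v-2,v+2]$ with $L(E)>0$ belongs to such sets $K$ with $\varepsilon$ arbitrarily small, and then $\gamma\ge L(E)-\varepsilon$. This proves that the spectrum in $\{L>0\}$ is pure point, with decay rate at least $L(E)$.

Faster decay is impossible. By [CS], almost surely $\limsup_{|n|\to\infty}|n|^{-1}\log\|A_n\|\le L(E)$ for all $E$ simultaneously, and $\|A_n^{-1}\|=\|A_n\|$. Theorem 1 is proved. ∎

## 3. Proof of Theorem 2

We follow the strategy of [Vi, ADZ1]: apply the invariance principle near periodic orbits with small exponent, and then, as in [ADZ1], continue analytically in the energy. The additional point is to identify what this yields when there is no fixed point.

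After recoding, $\Omega$ is defined by nearest-neighbour rules. We use these standard properties of Gibbs measures [Bo]:

* The measure $\mu$ has full support, and Hölder observables mix exponentially. So (M) holds.
* For admissible concatenations of words, $\mu[uu']$ is comparable to $\mu[u]\mu[u']$. So on a cylinder fixing the coordinates in $[-n,n]$, the measure $\mu$ is equivalent to the product of the laws of $(\omega_j)_{j\le-n}$ and $(\omega_j)_{j\ge n}$, restricted to the given end symbols. In particular, replacing a finite word by another admissible word with the same end symbols preserves null sets.

### 3.1. Holonomies

Fix $\kappa>0$ with $e^{2\kappa}\theta<1$. Suppose that $\|A_n(\omega)\|\le Me^{\kappa n}$ for $n\ge0$, and that $\omega'_j=\omega_j$ for $j\ge j_0$. By (1),
$$A_{n+1}(\omega)^{-1}A_{n+1}(\omega')=\big(I+O(M^2e^{2\kappa n}\theta^{n-j_0})\big)\,A_n(\omega)^{-1}A_n(\omega').$$
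Hence the limit
$$W^s_{\omega,\omega'}=\lim_{n\to+\infty}A_n(\omega')^{-1}A_n(\omega)$$
exists. Its norm and the rate of convergence are controlled by $M$ and $j_0$. We have
$$W^s_{\omega',\omega''}W^s_{\omega,\omega'}=W^s_{\omega,\omega''},\qquad A_n(\omega')W^s_{\omega,\omega'}=W^s_{T^n\omega,T^n\omega'}A_n(\omega).\tag{9}$$
Define $W^u$ in the same way, with $n\to-\infty$.

Let $p$ be a periodic point of period $t$, and let $Q(E)=A_t(p)$. Let $\chi_p(E)$ be $1/t$ times the logarithm of the spectral radius of $Q(E)$. Put
$$U_p=\{E\in\mathbb C:\chi_p(E)<\kappa\}.$$
This is a bounded open set containing $\sigma(H_p)=\{\chi_p=0\}$. Since $\chi_p$ is harmonic off $\sigma(H_p)$, the minimum principle shows that every component of $U_p$ contains a component of $\sigma(H_p)$.

Call $q\in\Omega$ *homoclinic* if it differs from $p$ in finitely many coordinates. Such points are dense. For each of them,
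$$\Psi_q(E)=(W^s_{p,q})^{-1}W^u_{p,q}$$
is holomorphic on $U_p$. By (9), $Q\Psi_qQ^{-1}=\Psi_{T^tq}$.

**Lemma 8.** *If $E\in Z\cap U_p$, then all the $\Psi_q(E)$ preserve a common probability measure on $\mathbb{RP}^1$.*

*Proof.* We use Ledrappier's invariance principle [Le] (see also [BGV]) in the following form. Let $S$ be an invertible measure-preserving map of a standard probability space. Let $\mathcal F$ be a $\sigma$-algebra with $S^{-1}\mathcal F\subset\mathcal F$ whose iterates generate. Consider an $\mathcal F$-measurable, log-integrable $SL(2,\mathbb R)$ cocycle with zero exponent. Then every invariant measurable family of probability measures on $\mathbb{RP}^1$ is $\mathcal F$-measurable modulo null sets.

By the Krylov–Bogolyubov argument, there is a measurable family with $m_{T\omega}=A_1(\omega)_*m_\omega$ almost everywhere. We first show that it is invariant under holonomies.

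Let $\pi\omega$ agree with $\omega$ at all $j\ge0$ and have a fixed admissible past depending only on $\omega_0$. Put
$$Y_M=\{\omega:\|A_n(\pi\omega)\|\le Me^{\kappa n}\text{ for all }n\ge0\}.$$
These sets belong to $\mathcal F=\sigma(\omega_j:j\ge0)$. Their union has full measure, because $L(E)=0$. On $Y_M$ the matrix $W(\omega)=W^s_{\omega,\pi\omega}$ is bounded.

Let $n=n(\omega)$ be the first return time to $Y_M$. It is $\mathcal F$-measurable, and the return map satisfies the hypotheses on $S$. By (9),
$$W(T^n\omega)A_n(\omega)W(\omega)^{-1}=W^s_{T^n\pi\omega,\,\pi T^n\omega}\,A_n(\pi\omega).$$
The right side shows that this cocycle is $\mathcal F$-measurable. The left side and Kac's lemma show that it is log-integrable with zero exponent. So $W(\omega)_*m_\omega$ depends only on $\pi\omega$, almost everywhere.

Let $M\to\infty$, repeat the argument in reversed time, and use (9). We obtain a $T$-invariant set $\Omega'$ of full measure with the following property: if $\omega,\omega'\in\Omega'$ differ in finitely many coordinates, then
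$$m_{\omega'}=(W^s_{\omega,\omega'})_*m_\omega=(W^u_{\omega,\omega'})_*m_\omega .\tag{10}$$

We now pass to the periodic point. Let $Y_M^-$ be the time-reversed analogue of $Y_M$. Fix $M$ so that both sets meet $\{\omega_0=p_0\}$ in positive measure. For $n\in t\mathbb N$, consider the points $\omega$ that agree with $p$ on $[-n,n]$ and satisfy $T^n\omega\in Y_M$ and $T^{-n}\omega\in Y_M^-$. They form a set of positive measure. They also satisfy
$$\|A_j(\omega)\|\le M'e^{\kappa|j|}\quad(j\in\mathbb Z),\qquad\text{with }M'\text{ independent of }n.\tag{11}$$
To see this, choose norms along the orbit of $p$ in which each $A_1(T^jp)$ has norm at most $e^\kappa$. For $0\le j\le n$, the matrix $A_1(T^j\omega)$ differs from it by $O(\theta^{n-j})$, and these errors have bounded sum. For $j>n$, use $T^n\omega\in Y_M$. Negative $j$ are treated in the same way.

If $q=p$ outside $(-n,n)$, let $\omega^q$ be obtained from $\omega$ by substituting the coordinates of $q$ on $[-n,n]$. Choose $\omega=\omega(n)$ in the set above so that $\omega$ and all the $\omega^q$ lie in $\Omega'$. By (10), the matrix $(W^s_{\omega,\omega^q})^{-1}W^u_{\omega,\omega^q}$ preserves $m_{\omega}$.

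For fixed $q$, the limits defining these holonomies are uniform in $n$, by (11). So this matrix tends to $\Psi_q$ as $n\to\infty$. Any weak limit point of $m_{\omega(n)}$ is the required measure. ∎

### 3.2. Rigid components

Call a component $U$ of some $U_p$ **rigid** if $Z\cap U$ is uncountable.

**Lemma 9.** *On a rigid component $U$, every $\Psi_q$ commutes with $Q$.*

*Proof.* By Furstenberg's lemma, a subgroup of $SL(2,\mathbb R)$ preserving a probability measure on $\mathbb{RP}^1$ is either conjugate into $SO(2)$ or preserves a set of one or two lines. In each case its elements satisfy
$$\operatorname{tr}(g^2h^2g^{-2}h^{-2})=2.\tag{12}$$
By Lemma 8 and the identity theorem, (12) holds throughout $U$ for all words $g,h$ in the $\Psi_q^{\pm1}$.

There are uncountably many real $E\in U$ at which $Q(E)$ is conjugate to an irrational rotation. Fix one. Let $\mathsf K$ be the closure of the powers of $Q$, which is a conjugate of $SO(2)$. Let $\Gamma$ be the closed group generated by the $\Psi_q$. It is normalized by $\mathsf K$, and it is a proper subgroup of $SL(2,\mathbb R)$ by (12).

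The only proper subalgebras of $\mathfrak{sl}(2,\mathbb R)$ invariant under $\mathsf K$ are $0$ and $\operatorname{Lie}\mathsf K$. If $\operatorname{Lie}\Gamma=0$, then $\Gamma$ is discrete, so the connected group $\mathsf K$ centralizes it. Otherwise $\Gamma$ normalizes $\mathsf K$, so $\Gamma=\mathsf K$. In both cases $\Psi_q$ commutes with $Q$ at $E$. Apply the identity theorem again. ∎

**Lemma 10.** *Let $U$ be rigid, and put $\Sigma_U=\sigma(H_p)\cap U$. Then*
$$\sigma(H_\omega)\cap U=\Sigma_U=Z\cap U\quad\text{for every }\omega .$$
*For all but finitely many $E\in\Sigma_U$, we have $\sup_{n,\omega}\|A_n(\omega)\|<\infty$.*

*Proof.* By Lemma 9, we may define the holomorphic function
$$Q_q=W^s_{p,q}\,Q\,(W^s_{p,q})^{-1}=W^u_{p,q}\,Q\,(W^u_{p,q})^{-1}$$
on $U$. Let $E\in U\setminus\sigma(H_p)$. By (9), the contracting eigenvector $e_+$ of $Q_q$ is the initial condition of a solution for $H_q$ that decays exponentially at $+\infty$. The expanding eigenvector $e_-$ gives a solution that decays at $-\infty$.

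These vectors are independent, so $E$ is not an eigenvalue of $H_q$. Since $H_q-H_p$ is compact, $E\notin\sigma(H_q)$. By density of homoclinic points and strong convergence, the open set $U\setminus\sigma(H_p)$ misses $\sigma(H_\omega)$ for every $\omega$. In particular, $L>0$ there.

Normalize $e_\pm$ to unit length. The Green function is the product of the two decaying solutions divided by their Wronskian. Its entries at the sites $-1$ and $0$ therefore give
$$|\det(e_-,e_+)|^{-1}\le C\big(1+\|(H_q-E)^{-1}\|\big).$$
So $Q_q$ is bounded, uniformly in $q$, on small contours in $U$ surrounding the components of $\Sigma_U$. By the maximum principle, it is uniformly bounded on $\Sigma_U$.

Now let $E\in\Sigma_U$ with $|\operatorname{tr}Q|<2$. This excludes only finitely many energies. The matrices $Q_q$ are bounded and have the same trace in $(-2,2)$. Their fixed points in the upper half-plane therefore lie in a compact set.

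By (9), $A_{nt}(q)$ sends the fixed point of $Q_q$ to that of $Q_{T^{nt}q}$. Hence $A_n(q)$ is bounded uniformly in $n$ and $q$. By density, the same holds for all $\omega$.

It follows that $E\in\sigma(H_\omega)$ and $L(E)=0$. The first conclusion extends to all of $\Sigma_U$ because spectra are closed. The second extends because $L$ is subharmonic and an interval is non-thin at each of its points [Ra, §3.8]. ∎

### 3.3. Completion of the proof

Let $\Sigma_0$ be the union of the sets $\Sigma_U$ over all rigid components, for all $p$.

By Kalinin's theorem [Ka, Theorem 1.4], the Lyapunov exponents of a Hölder cocycle over $(\Omega,T,\mu)$ are limits of exponents of periodic orbits. So every $E\in Z$ lies in some $U_p$. There are countably many pairs $(p,U)$. By Lemma 10, $Z\setminus\Sigma_0$ is countable, and $\Sigma_0$ is a union of components of $\sigma(H_\omega)$ for every $\omega$.

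*Claim: $Z$ cannot contain the whole spectrum of a periodic Schrödinger operator.*

Suppose it does. Let that operator have period $t$, discriminant $\Delta$, density of states $N_0$ and Lyapunov exponent $L^0$. The Thouless formula gives $\int L^0\,dN=\int L\,dN_0=0$. So $N$ is carried by the periodic spectrum, where both $L$ and $L^0$ vanish. Thus $N-N_0$ has zero logarithmic energy, and $N=N_0$.

Since $\Delta$ pushes $N_0$ forward to the arcsine law on $[-2,2]$,
$$\mathbb E\|\Delta(H)\delta_0\|^2=\int\Delta^2\,dN_0=2 .$$
The polynomial $\Delta$ is monic of degree $t$, so $\Delta(H)\delta_0$ equals $1$ at the sites $\pm t$. It must therefore vanish elsewhere, almost surely. Its value at $t-1$ is $V(0)+\dots+V(t-1)$ plus a constant. Hence $f\circ T^t=f$ almost everywhere. By mixing, $f$ is constant, a contradiction. This proves the claim.

The spectrum of a $d$-periodic operator has at most $d$ components. By the claim, $\Sigma_0$ consists of at most $d-1$ of them. This proves assertion 1 and the first part of assertion 3.

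Suppose (1) holds for all $\theta$ and $\Sigma_0\ne\emptyset$. Fix $p$, and take $\kappa$ so large that one component of $U_p$ contains all of $\sigma(H_p)$. It contains $\Sigma_0$, so it is rigid. Lemma 10 gives $\sigma(H_p)\subset Z$, contradicting the claim. This completes assertion 3.

For assertion 2, we first show that a fixed $E\in Z$ is almost surely not an eigenvalue of $H$ or $H^+$. Otherwise, by ergodicity, there is almost surely a nonzero solution tending to $0$ at $+\infty$. It is unique up to scalars, so it defines a measurable invariant line field, spanned by unit vectors $e(\omega)$.

Then $\log\|A_n(\omega)e(\omega)\|$ is a Birkhoff sum of a bounded function. Its mean is zero because $L(E)=0$, yet it tends to $-\infty$. This contradicts the recurrence of mean-zero Birkhoff sums [At].

Thus any fixed countable subset of $Z$ almost surely has zero spectral measure. On $\Sigma_0$, outside a finite set, all solutions are bounded, so the spectrum there is purely absolutely continuous [Si]. On $\mathbb R\setminus Z$, Theorem 1 applies. ∎

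## 4. Proof of Theorem 3

We start with a random word model as in [DSS], with two words. We then tune each word, with exponentially weak dependence on distant words, so that reflection cancels on a whole interval of energies.

### 4.1. The model

Consider the Markov chain with the two cycles
$$\mathsf w\to\mathsf b\to\mathsf w,\qquad \mathsf w\to\mathsf b'\to\mathsf b''\to\mathsf w,$$
each chosen with probability $1/2$. It is mixing, since the cycle lengths are $2$ and $3$. A trajectory is a sequence of cells. Cell $n$ consists of one *well* $\mathsf w$ followed by $\xi_n\in\{1,2\}$ *barrier* sites.

Define
$$\varphi_1(t)=\sigma_1(t)=\frac1t,\qquad\varphi_2(t)=\frac1{t^2-1},\qquad\sigma_2(t)=\frac t{t^2-1}.$$
Let $b_n,c_n$ be small real parameters, to be chosen. Let $h_n>0$ solve $\varphi_{\xi_n}(h_n)=\varepsilon(1+c_n)$. In cell $n$, set
$$V=-h_n\ \text{ on the barrier},\qquad V=\varepsilon b_n-\sigma_{\xi_n}(h_n)-\sigma_{\xi_{n-1}}(h_{n-1})\ \text{ at the well}.$$

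Write $E=\varepsilon x$, and let $u_n$ be the value of a solution at well $n$. Its values at the first and last barrier sites of cell $n$ are $\sigma u_n+\varphi u_{n+1}$ and $\varphi u_n+\sigma u_{n+1}$. Here $\sigma=\sigma_{\xi_n}$ and $\varphi=\varphi_{\xi_n}$ are evaluated at $h_n+\varepsilon x$. The eigenvalue equation therefore becomes
$$\alpha_n u_{n+1}+\alpha_{n-1}u_{n-1}+\beta_nu_n=xu_n,\tag{13}$$
where
$$\alpha_n=\frac{\varphi_{\xi_n}(h_n+\varepsilon x)}\varepsilon,\qquad\beta_n=b_n+s_n+s_{n-1},\qquad s_n=\frac{\sigma_{\xi_n}(h_n+\varepsilon x)-\sigma_{\xi_n}(h_n)}\varepsilon .$$

Put $\vartheta=\min(\theta^3,1/2)$ and $R=8/\vartheta$. Let $\mathcal W$ be the Banach algebra of real power series $\sum y_jx^j$ with norm $\sum|y_j|R^j$.

For complex $|c_n|<1/2$, we have $|h_n|^{-2}=O(\varepsilon)$. Also $\varphi_i'(t)$ and $\sigma_i'(t)$ are $O(|t|^{-2})$ for large $|t|$. So $\alpha_n-(1+c_n)$ and $s_n$ are holomorphic and $O(\varepsilon)$ on $\{|c_n|<1/2,\ |x|<2R\}$. By Cauchy's estimates, for $|c_n|\le1/4$,
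$$\alpha_n-(1+c_n),\quad s_n,\quad\text{and their }c_n\text{-derivatives are }O(\varepsilon)\text{ in }\mathcal W.\tag{14}$$

### 4.2. Choosing the parameters

We look for $b_n,c_n\in\mathbb R$ and $g_n,k_n\in\mathcal W$ such that
$$k_n+k_{n-1}=2(x-\beta_n)g_n,\qquad k_n^2-4\alpha_n^2g_ng_{n+1}=x^2-4 .\tag{15}$$
These are modelled on the classical identities for products of two solutions of a Jacobi equation (see [Te]).

Write $g_n=1+G_n$ and $k_n=x+K_n$. Then (15) is equivalent to
$$\begin{aligned}xG_n-b_n&=\tfrac12(K_n+K_{n-1})+s_n+s_{n-1}+\beta_nG_n,\\ xK_n-4c_n&=2\big(\alpha_n^2(1+G_n)(1+G_{n+1})-1-2c_n\big)-\tfrac12K_n^2 .\end{aligned}\tag{16}$$
Take the left sides, $y_n=xG_n-b_n$ and $z_n=xK_n-4c_n$, as the unknowns. They determine all the other quantities:
$$b_n=-y_n(0),\qquad c_n=-\tfrac14z_n(0),\qquad G_n=\frac{y_n-y_n(0)}x,\qquad K_n=\frac{z_n-z_n(0)}x .$$
In particular, $\|G_n\|\le\|y_n\|/R$ and $\|K_n\|\le\|z_n\|/R$.

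Thus (16) is a fixed point equation $(y,z)=\Phi_\xi(y,z)$ in $\ell^\infty(\mathbb Z;\mathcal W^2)$, with the maximum norm on $\mathcal W^2$. By (14), the map $\Phi_\xi$ is a sum of three parts:

* the linear map with components $\big(\tfrac12(K_n+K_{n-1}),\ 2(G_n+G_{n+1})\big)$, whose norm is at most $4/R=\vartheta/2$;
* a polynomial map, independent of $\varepsilon$ and $\xi$, with no constant or linear term;
* a map of $C^1$ norm $O(\varepsilon)$ on the unit ball, uniformly in $\xi$.

Choose a small closed ball about $0$, and then choose $\varepsilon$ small. Every $\Phi_\xi$ is then a $\vartheta$-contraction of that ball. Its unique fixed point has norm $O(\varepsilon)$ and is equivariant under shifts of $\xi$.

The $n$-th component of $\Phi_\xi$ involves only the indices $n-1,n,n+1$. So the $n$-th component of $\Phi_\xi^j(0)$ depends only on $\xi_{n-j},\dots,\xi_{n+j}$. It is within $O(\vartheta^j)$ of the fixed point. Since cells have at most three sites, the potential has the form $f(T^n\omega)$ with $f$ satisfying (1).

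The values of $f$ are $o(1)$ at wells, and asymptotic to $-\varepsilon^{-1}$ and $-\varepsilon^{-1/2}$ on the two kinds of barrier. So $f$ is non-constant, and $V_\omega$ determines $\omega$. In particular, the process $V$ has positive entropy.

### 4.3. The spectrum

Let $x\in(-2,2)$ and $\zeta=\sqrt{4-x^2}$. The numbers $g_n(x)$ and $\alpha_n(x)$ are real and equal to $1+O(\varepsilon)$. Define $(u_n)_{n\in\mathbb Z}$ by
$$u_0=\sqrt{g_0},\qquad\frac{u_{n+1}}{u_n}=\frac{k_n+i\zeta}{2\alpha_ng_n}.$$
The second identity in (15) gives
$$|u_n|^2=g_n,\qquad\frac{u_{n-1}}{u_n}=\frac{k_{n-1}-i\zeta}{2\alpha_{n-1}g_n}.$$
The first identity then shows that $u$ solves (13).

Since $u_1/u_0$ is not real, $u$ and $\bar u$ are independent bounded solutions. Hence, for every $\omega$ and every $E\in(-2\varepsilon,2\varepsilon)$, all solutions of $H_\omega\psi=E\psi$ are bounded. In particular, $(-2\varepsilon,2\varepsilon)\subset Z$.

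For $\xi\equiv1$, all quantities are independent of $n$, and the potential has period $2$. By Theorem 2, $\Sigma_0$ is a single interval. It contains $[-2\varepsilon,2\varepsilon]$ and lies in the spectrum of this periodic operator. For this operator, (15) gives
$$\big((x-\beta)^2-4\alpha^2\big)g^2=x^2-4 .$$
So (13) has no nonzero bounded solution for real $x$ with $2<|x|\le R$. Therefore $\Sigma_0=[-2\varepsilon,2\varepsilon]$.

Finally, $\langle\delta_y,H_\omega\delta_y\rangle<-2\varepsilon$ at every barrier site $y$, so there is spectrum outside $\Sigma_0$. The spectral types are given by Theorem 2. ∎
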